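# Non-existence of the low Mach number limit for non-isentropic flows on the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a non-isentropic gas, sound travels through a temperature field that it also helps to move. We show that, on the torus and for ill-prepared data, the low Mach number limit of such a gas does not exist in general. For the Euler, Navier–Stokes and Navier–Stokes–Fourier systems we give analytic data, independent of the Mach number $\varepsilon$, for which the temperature and the density have no limit at any small positive time. The solutions do converge after a translation by $|\log\varepsilon|/(3\sqrt3)$, so their limit points form a circle. The main difficulty is that this behavior grows out of a perturbation of size $\varepsilon$ hidden under oscillations of size one. We isolate it by estimating the incompressible part of the momentum in place of the velocity, as Gao, Wu, Yao and Yu did for the limit of large volume viscosity.

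## 1. Introduction

Slow flows of a gas are usually described by equations from which sound has been removed. These equations are derived by letting the Mach number $\varepsilon$ tend to zero in

$$
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho u)=0,\\
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\varepsilon^{-2}\nabla P=\operatorname{div}\mathbb S(u),\\
\partial_tP+u\cdot\nabla P+\gamma P\operatorname{div}u=\kappa\Delta\theta+(\gamma-1)\varepsilon^2\,\mathbb S(u):\nabla u,\\
\gamma P=\rho\theta .
\end{cases}\tag{1.1}
$$

Here $\rho,u,P,\theta$ are the density, velocity, pressure and temperature of a perfect gas, and $\mathbb S(u)=\mu(\nabla u+\nabla u^{T})+\lambda\operatorname{div}u\,I$. The constants satisfy $\gamma>1$, $\kappa\ge0$, and either $\mu=\lambda=0$ or $\mu>0$, $\mu+\lambda>0$. In particular, the Euler equations are included.

Write $P=\gamma^{-1}+\varepsilon q$. The data are *ill-prepared* if $(q,u,\theta)$ is only assumed to be bounded initially. The formal limit of (1.1) is

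$$
\begin{cases}
\rho\theta=1,\qquad \operatorname{div}u=\kappa\Delta\theta,\qquad \partial_t\rho+\operatorname{div}(\rho u)=0,\\
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla\Pi=\operatorname{div}\mathbb S(u).
\end{cases}\tag{1.2}
$$

For isentropic flows the limit is well understood, beginning with Klainerman and Majda [13]. Sound does not disperse on the torus, but it decouples from the incompressible flow, which converges for ill-prepared data. See Schochet [20], Lions and Masmoudi [15] and Danchin [5].

For non-isentropic flows, Schochet [19] treated well-prepared data. For the Euler equations with ill-prepared data, Métivier and Schochet [16] proved uniform bounds on $\mathbb R^d$ and $\mathbb T^d$, and convergence on $\mathbb R^d$. Alazard [1] extended both results to (1.1).

On the torus, the acoustic frequencies depend on the unknown temperature and may cross. Métivier and Schochet [17] proved convergence for $d=1$. For $d\ge2$ they derived averaged equations formally, and justified them generically for certain finite-dimensional truncations. Bresch, Desjardins, Grenier and Lin [4] gave the formal viscous theory, and Drivas and Glukhovskiy [6] recently gave a geometric account of such averaged limits. Convergence for general data on $\mathbb T^d$, $d\ge2$, is recorded as open for both the Euler and Navier–Stokes equations in [10]. Recent convergence theorems concern other settings: no-slip walls [8], the domain $\mathbb R\times\mathbb T^2$ [11], a homogeneous limit [14], or a fixed density profile [18].

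We answer this question in the negative. The closest precedent known to us is finite-dimensional. Takens [21] showed that a mechanical system with a strong constraining force can have a family of limits when two normal frequencies meet and the data are perturbed; see also Bornemann [3]. Here the data are fixed, and we determine all the limits.

### 1.1. Statement of results

Let $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ and $A_\theta=-\operatorname{div}(\theta\nabla\,\cdot)$. Let $\Theta=\Theta(x_2)$ be smooth, positive and non-constant. Take an eigenfunction

$$
\Phi_0=e^{ix_1}\phi(x_2),\qquad A_\Theta\Phi_0=\omega_0^2\Phi_0,\qquad \|\Phi_0\|_{L^2}=1,
$$

with $\phi$ real and $\omega_0>0$. We assume that

$$
\omega_0^2\text{ has multiplicity exactly two, and }4\omega_0^2\text{ is not an eigenvalue of }A_\Theta. \tag{H}
$$

For any $a>0$ and any smooth $V(x_2)$, consider a sound wave travelling along the layers of $\Theta$:

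$$
\theta(0)=\Theta,\qquad q(0)=a\phi\cos x_1,\qquad u(0)=Ve_1+\kappa\nabla\Theta+\frac a{\omega_0}\Theta\nabla(\phi\sin x_1). \tag{1.3}
$$

These data do not depend on $\varepsilon$. Set $G=\nabla\Phi_0\cdot\nabla\Phi_0=e^{2ix_1}(\phi'^2-\phi^2)$, and let $\mathbb P$ be the Leray projector.

Our first result shows that the limit does not exist.

**Theorem 1.1.** *Assume (H). There are $T,C>0$ and $c_*\in\mathbb C\setminus\{0\}$ such that the classical solutions of (1.1), (1.3) exist on $[0,T]$ for small $\varepsilon$ and satisfy*

$$
\limsup_{\varepsilon\to0}\Big|\int_{\mathbb T^2}\theta^\varepsilon(t)\,G\,dx-c_*t^2\,\varepsilon^{-2i/(3\sqrt3)}\Big|\le Ct^{17/6},\qquad 0<t\le T. \tag{1.4}
$$

*For every $t\in(0,T]$, none of $\theta^\varepsilon(t)$, $\rho^\varepsilon(t)$, $\mathbb P(\rho^\varepsilon u^\varepsilon)(t)$ converges in $\mathcal D'(\mathbb T^2)$ as $\varepsilon\to0$.*

**Remark 1.2.** By Lemma 2.3, (H) holds for $\Theta=1+\beta\cos x_2$ and its lowest mode, for all small $\beta\ne0$. The data may thus be analytic and arbitrarily close to a constant state.

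Adding variables on which nothing depends gives the same conclusion on $\mathbb T^d$ for all $d\ge2$. With $V=0$ the example is symmetric under $x_2\mapsto-x_2$. It therefore also applies in the channel $\mathbb T\times(0,\pi)$ with impermeable, stress-free, insulated walls.

Our second result describes all limit points. They solve the averaged system

$$
\begin{cases}
\rho\theta=1,\qquad \operatorname{div}u=\kappa\Delta\theta,\qquad \partial_t\rho+\operatorname{div}(\rho u)=0,\\
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla\Pi=\operatorname{div}\mathbb S(u)+\frac12W\nabla\theta,\\
W=\sum_\pm E_\pm\omega_\pm^{-2}|\nabla\phi_\pm|^2,\qquad \dot E_\pm=\Gamma_\pm E_\pm .
\end{cases}\tag{1.5}
$$

Here $\omega_-^2\le\omega_+^2$ are the two eigenvalues of $A_{\theta(t)}$ near $\omega_0^2$, with real normalized eigenfunctions $\phi_\pm$. The coefficients $\Gamma_\pm$ are given in (4.2).

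**Theorem 1.3.** *Assume (H), and decrease $T$ if necessary. There is a pair $(\theta_*,u_*)$ such that, as $\varepsilon\to0$,*

$$
(\theta^\varepsilon,u^\varepsilon)\Big(t,\ x_1+\frac{|\log\varepsilon|}{3\sqrt3},\ x_2\Big)\longrightarrow(\theta_*,u_*)(t,x)
$$

*on $[0,T]\times\mathbb T^2$, uniformly for $\theta$ and weakly-$*$ in $L^\infty$ for $u$. The limit solves (1.5), with $\omega_-<\omega_+$ for $t>0$ and*

$$
\theta_*(0)=\Theta,\qquad u_*(0)=Ve_1+\kappa\nabla\Theta,\qquad E_\pm(0)=\tfrac14a^2(1\mp2\ell), \tag{1.6}
$$

*where $\ell\in(0,\frac12]$ is a universal constant. For every $t>0$, $\theta_*(t)$ depends on $x_1$. The limit points of $(\theta^\varepsilon,u^\varepsilon)$ are exactly the $x_1$-translates of $(\theta_*,u_*)$, and none of them solves (1.2).*

**Remark 1.4.** For the Euler equations, (4.2) reduces to $\Gamma_\pm=\dot\omega_\pm/\omega_\pm$. The actions $E_\pm/\omega_\pm$ are then constant, as in [17]. Theorem 1.3 shows that the averaged system has a circle of solutions with the same data, and that each is reached along some sequence of Mach numbers.

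Our data have a double acoustic eigenvalue. We make no claim about generic data or about general bounded domains.

### 1.2. Main difficulties and strategies

The limiting data (1.6) do not depend on $x_1$. We must find the perturbation that breaks this symmetry and follow its phase. The incompressible part of the velocity is unsuitable for this. Its equation contains $\varepsilon^{-1}\mathbb P(\theta\nabla q)$, and it oscillates with amplitude of order one.

Gao, Wu, Yao and Yu [7] met the same obstacle in the compressible FENE model with large volume viscosity. They observed that the singular term is absent from the equation for $\mathbb P\mathcal M$, where $\mathcal M=\rho u$. Hence $\mathbb P\mathcal M$ obeys a better time-weighted estimate than $\mathbb Pu$, and its time integral controls the transport of the density. We follow this plan, starting from

$$
\partial_t\mathbb P\mathcal M=\mathbb P\operatorname{div}\big(\mathbb S(u)-\rho u\otimes u\big). \tag{1.7}
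$$

A curl form of this cancellation is already used for the uniform bounds in [16]. We need a quantitative version: the $x_1$-dependent part of $\mathbb P\mathcal M$ starts at size $\varepsilon$ and grows only through the reflected wave.

Four scalars then govern the solution:

- the splitting $\chi$ of the double eigenvalue;
- a component $\eta$ of $\mathbb P\mathcal M$;
- the correlation $S$ of the incident and reflected waves;
- the difference $D$ of their energies.

Up to remainders, they satisfy

$$
\dot\chi=\eta,\qquad\dot\eta=-gS,\qquad\varepsilon\dot S=-i\chi D,\qquad\varepsilon\dot D=4\operatorname{Im}(\bar\chi S),
$$

with $g>0$. Equation (1.7) also gives the effective initial value $\eta=ig\varepsilon/(4\omega_0)$, which is not zero.

While $D\approx1$, the solution grows like $\exp\big(e^{i\pi/6}(g/\varepsilon)^{1/3}t\big)$. The growth lasts for a time of order $\varepsilon^{1/3}|\log\varepsilon|$, and meanwhile the phase turns by a multiple of $\log\varepsilon$. Afterwards the phase is almost frozen. We use an exponential time weight in the first stage and polynomial weights in the second.

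The reduced system is a classical model of the Jahn–Teller effect [9], and its cubic growth rate is familiar from free-electron lasers [2]. Our work is to derive it from (1.1) with remainders smaller than the initial perturbation.

Section 2 contains the notation and auxiliary lemmas. Theorem 1.1 is proved in Section 3, and Theorem 1.3 in Section 4.

## 2. Preliminaries

### 2.1. Notations

We write $\|f\|_m=\|f\|_{H^m}$ and $\|f\|=\|f\|_0$. Integrals without limits are over $\mathbb T^2$. A bar is complex conjugation, and the dot product is bilinear. Constants in $\lesssim$ and $O(\cdot)$ are independent of $\varepsilon$ and $t$. The derivative of $F$ at $\theta$ in the direction $\vartheta$ is $F'_\theta[\vartheta]$.

Let $f_{[j]}$ be the component of $f$ proportional to $e^{ijx_1}$. Put $\langle f\rangle=f_{[0]}$, $f^\sharp=f-\langle f\rangle$ and $\mathcal T_cf=f(x_1+c,x_2)$. A scalar functional $F$ has *weight* $j$ if $F\circ\mathcal T_c=e^{ijc}F$ for all $c$.

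The inverse $A_\theta^{-1}$ acts on the mean-free part of its argument. Every vector field splits as

$$
w=\mathbb P_\theta w+\theta\nabla\psi,\qquad\psi=-A_\theta^{-1}\operatorname{div}w,\qquad\operatorname{div}\mathbb P_\theta w=0 .
$$

If $\psi$ is a real eigenfunction of $A_\theta$, expanding the divergence gives

$$
\mathbb P\operatorname{div}(\theta\nabla\psi\otimes\nabla\psi)=-\tfrac12\mathbb P(|\nabla\psi|^2\nabla\theta). \tag{2.1}
$$

Finally, set

$$
\Xi=\mathbb P_\Theta(\Theta G\nabla\Theta),\qquad g=\frac{a^2}{8\omega_0^3}\int\frac{|\Xi|^2}{\Theta}.
$$

Then $\Xi=\Xi_{[2]}$. For divergence-free $v$ we have

$$
\int\Theta^{-1}v\cdot\Xi=\int G\,v\cdot\nabla\Theta,\qquad\text{and hence}\qquad\int\bar G\,\nabla\Theta\cdot\Xi=\int\frac{|\Xi|^2}\Theta. \tag{2.2}
$$

### 2.2. Auxiliary lemmas

The first lemma is Alazard's uniform existence theorem. For the Euler equations it is due to [16].

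**Lemma 2.1** ([1, Theorem 1.2]). *Let $s>2$ be an integer. Suppose that the initial values of $(q,u,\theta)$ are bounded in $H^{s+1}(\mathbb T^2)$, with $P$ and $\theta$ bounded below by a positive constant. Then there are $T,C>0$, independent of $\varepsilon\in(0,1]$, such that (1.1) has a unique classical solution on $[0,T]$, and $\|(q,u,\theta)(t)\|_s\le C$.*

We apply it with $s=90$. All fields below then stay in compact subsets of $H^{84}$, on which smooth maps have bounded derivatives.

By (H) and the min–max principle, there are $d_0\in(0,\omega_0/3)$ and an $L^\infty$-ball $\mathcal U$ around $\Theta$ with the following property. For $\theta\in\mathcal U$, the operator $A_\theta^{1/2}$ has exactly two eigenvalues within $d_0$ of $\omega_0$, and

$$
\text{its other nonzero eigenvalues are at distance at least }3d_0\text{ from }\{0,\omega_0,2\omega_0\}. \tag{2.3}
$$

Let $\pi_\theta$ be the spectral projector of this pair, and let $\Omega$ be the restriction of $A_\theta^{1/2}$ to its range.

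**Lemma 2.2.** *If $\mathcal U$ is small, there are maps $\Phi(\theta)\in H^{m+1}$, $\omega(\theta)\in\mathbb R$, $\chi(\theta)\in\mathbb C$, smooth on $\mathcal U\cap H^m$ for every $m\ge2$, such that $(\Phi,\bar\Phi)$ is an orthonormal basis of $\operatorname{Ran}\pi_\theta$ and*

$$
\Omega\Phi=\omega\Phi+\chi\bar\Phi,\qquad\Phi(\Theta)=\Phi_0 .
$$

*They have the following properties.*

1. *$\Phi(\mathcal T_c\theta)=e^{-ic}\mathcal T_c\Phi(\theta)$, and $\chi$ has weight $-2$. In particular $\chi(\langle\theta\rangle)=0$.*
2. *$\chi'_\Theta[\vartheta]=(2\omega_0)^{-1}\int\vartheta G$.*
3. *For $j=-1,0$, the derivative $(\Phi'_\theta,\omega'_\theta,\chi'_\theta)$ is bounded from $H^j$ to $H^{j+1}\times\mathbb C^2$, and depends smoothly on $\theta\in\mathcal U\cap H^7$.*

*Proof.* The projector $\pi_\theta$ is a contour integral of the resolvent, so it is smooth in $\theta$ [12]. Put $\Phi=\pi_\theta(\pi_\Theta\pi_\theta\pi_\Theta)^{-1/2}\Phi_0$, with the root taken on $\operatorname{Ran}\pi_\Theta$. The operator applied to $\Phi_0$ is a real isometry and is equivariant under $\mathcal T_c$. This gives the basis and (1).

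Since $A_\theta\Phi=\Omega^2\Phi$,

$$
\omega^2+|\chi|^2=\int\theta|\nabla\Phi|^2,\qquad2\omega\chi=\int\theta\nabla\Phi\cdot\nabla\Phi. \tag{2.4}
$$

Differentiating the second identity at $\Theta$ and using $\int\Phi^2\equiv0$ gives (2).

If $\phi_\pm$ is a real orthonormal eigenbasis of $\operatorname{Ran}\pi_\theta$, then

$$
\pi'_\theta[\vartheta]=\sum_\pm(f_\pm\otimes\phi_\pm+\phi_\pm\otimes f_\pm),\qquad f_\pm=(A_\theta-\omega_\pm^2)^{-1}(1-\pi_\theta)\operatorname{div}(\vartheta\nabla\phi_\pm).
$$

Elliptic regularity gives $\|f_\pm\|_{j+1}\lesssim\|\vartheta\|_j$. Together with (2.4) and the smoothness of the resolvent, this gives (3). ∎

The next lemma shows that the coupling does not degenerate and that (H) can be satisfied.

**Lemma 2.3.** *We have $g>0$. Moreover, (H) holds for $\Theta=1+\beta\cos x_2$ with small $\beta\ne0$, if $\omega_0^2$ is the lowest positive eigenvalue.*

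*Proof.* If $\Xi=0$, then $G\nabla\Theta$ is a gradient, so $\Theta'(\phi'^2-\phi^2)\equiv0$. Choose an interval on which $0<|\Theta'|<\omega_0^2$ and $\phi\ne0$. There $\phi'=\pm\phi$. The equation $-(\Theta\phi')'+\Theta\phi=\omega_0^2\phi$ then gives $|\Theta'|=\omega_0^2$, a contradiction.

For the example, $A_\Theta=-\Delta+\beta B$, where

$$
Be^{ik\cdot x}=\tfrac12\sum_\pm k\cdot(k\pm e_2)\,e^{i(k\pm e_2)\cdot x}.
$$

On the eigenspaces $|k|^2=1$ and $|k|^2=4$, the first-order perturbation vanishes. The second-order one is diagonal, with entries

$$
\frac14\sum_\pm\frac{(k\cdot(k\pm e_2))^2}{|k|^2-|k\pm e_2|^2}.
$$

Up to $O(\beta^3)$, the eigenvalues issuing from $k=\pm e_1,\pm e_2,\pm2e_1,\pm2e_2$ are therefore

$$
1-\tfrac12\beta^2,\qquad1-\tfrac13\beta^2,\qquad4-8\beta^2,\qquad4-\tfrac{22}{15}\beta^2 .
$$

The first is $\omega_0^2$, and $4\omega_0^2=4-2\beta^2+O(\beta^3)$. This proves (H). ∎

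The last lemma concerns the system

$$
X'=Y,\qquad Y'=-S,\qquad S'=-iXD,\qquad D'=4\operatorname{Im}(\bar XS) \tag{2.5}
$$

in $\mathbb C^3\times\mathbb R$. Put $\nu=e^{i\pi/6}$, $\mathbf v=(1,\nu,-\nu^2)$ and $b(\tau)=e^{\sqrt3\tau/2}$. The matrix $\mathsf A:(X,Y,S)\mapsto(Y,-S,-iX)$ has eigenvalues $\nu$, $e^{5i\pi/6}$, $-i$. Also $\mathsf A\mathbf v=\nu\mathbf v$, and $|e^{\tau\mathsf A}|\lesssim b(\tau)$ for $\tau\ge0$.

**Lemma 2.4.** *For each $c\ne0$, at most one solution of (2.5) satisfies*

$$
(X,Y,S)=ce^{\nu\tau}\mathbf v+O(b^3),\qquad D=1+O(b^2)\qquad(\tau\to-\infty). \tag{2.6}
$$

*For such a solution $X$ never vanishes. With $n=X/|X|$, we have as $\tau\to+\infty$*

$$
n\to n_*,\qquad\operatorname{Re}(\bar nS)\to-\ell,\qquad\frac{\operatorname{Re}(\bar nY)}\tau\to\ell,\qquad\frac{2|X|}{\tau^2}\to\ell,
$$

*where $|n_*|=1$, and $\ell\in(0,\frac12]$ does not depend on $c$.*

*Proof.* For two such solutions, let $M$ be the supremum of $|\delta(X,Y,S)|/b^3$ over $\tau\le\tau_1$, where $\delta$ denotes their difference. Then $|\delta D|\lesssim Mb^4$ and $|\delta(X(D-1))|\lesssim Mb^5$. Duhamel's formula from $-\infty$ gives $M\lesssim b(\tau_1)^2M$. Hence $M=0$ when $\tau_1$ is very negative.

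System (2.5) has three conserved quantities, whose values follow from (2.6):

$$
D^2+4|S|^2=1,\qquad\tfrac12|Y|^2+\operatorname{Re}(\bar XS)=0,\qquad4\operatorname{Im}(\bar XY)+D=1 .
$$

Let $r=|X|$. The second identity gives $(r^2)''=3|Y|^2$, so $r$ is positive and increasing. Since $|r'|\le|Y|$, it follows that $2rr''\ge r'^2$. That is, $\sqrt r$ is convex.

Moreover $r'^2\le|Y|^2\le2r|S|\le r$. Thus $(\sqrt r)'$ increases to a limit $p\in(0,\frac12]$. With $\ell=2p^2$ we get $r\sim\ell\tau^2/2$ and $\operatorname{Re}(\bar nY)=r'\sim\ell\tau$.

The third identity gives $|n'|\le1/(2r^2)$, so $n$ converges. It also gives $|Y|^2=r'^2+o(1)$, and therefore $\operatorname{Re}(\bar nS)=-|Y|^2/(2r)\to-\ell$. Changing $c$ amounts to a time translation and a rotation of $(X,Y,S)$, neither of which changes $\ell$. ∎

## 3. Instability of the travelling wave

We omit the superscript $\varepsilon$ and begin with the framework. Set $w=u-\kappa\nabla\theta$ and $U=(q,w)$. Since $\rho=(1+\gamma\varepsilon q)/\theta$, system (1.1) becomes

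$$
\begin{aligned}
&\partial_t\theta=\mathcal F(\theta,w)-\varepsilon\gamma^2\kappa\,q\theta\Delta\theta+O(\varepsilon^2),\\
&\partial_tU+\varepsilon^{-1}L_\theta U=\mathcal B(\theta,U)+O(\varepsilon),
\end{aligned}\tag{3.1}
$$

with remainders measured in $H^{84}$. Here $L_\theta U=(\operatorname{div}w,\theta\nabla q)$, $\mathcal B=(\mathcal B_q,\mathcal B_w)$, and

$$
\begin{aligned}
\mathcal F&=\kappa(\theta\Delta\theta-|\nabla\theta|^2)+\mathcal K_\theta w,&\mathcal K_\theta w&=-w\cdot\nabla\theta-(\gamma-1)\theta\operatorname{div}w,\\
\mathcal B_q&=-u\cdot\nabla q-\gamma q\operatorname{div}u,&\mathcal B_w&=-u\cdot\nabla u+\gamma q\theta\nabla q+\theta\operatorname{div}\mathbb S(u)-\kappa\nabla\mathcal F .
\end{aligned}
$$

In particular $\theta=\Theta+O(t)$, so $\theta(t)\in\mathcal U$ if $T$ is small.

The operator $L_\theta$ is skew-adjoint for the inner product $(\cdot,\cdot)_\theta$ with $(U,U)_\theta=\int(q^2+|w|^2/\theta)$. Write $w=v+\theta\nabla\psi$ with $v=\mathbb P_\theta w$, and let $q_m$ be the mean of $q$. Define $\zeta\in\mathbb C^2$ by

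$$
Z:=\pi_\theta q+i\Omega\pi_\theta\psi=a(\zeta_1\Phi+\zeta_2\bar\Phi).
$$

This gives the orthogonal decomposition

$$
U=(q_m,v)+U_c(\theta,\zeta)+R,\qquad U_c=(\operatorname{Re}Z,\ \theta\nabla\Omega^{-1}\operatorname{Im}Z).
$$

The remainder is $R=\mathbb Q_\theta U$, where $\mathbb Q_\theta$ projects onto all the other acoustic modes and commutes with $L_\theta$. Initially $\zeta=(1,0)$ and $R=0$.

We follow $\chi=\chi(\theta)$ and

$$
\eta=-\frac1{2\omega_0}\int\mathbb P\mathcal M\cdot\Xi,\qquad S=\bar\zeta_1\zeta_2,\qquad D=|\zeta_1|^2-|\zeta_2|^2 .
$$

The remainders are measured by

$$
\mathcal E(t)=\varepsilon+\sup_{[0,t]}\big(\|\theta^\sharp\|_7+\|\mathbb P\mathcal M^\sharp\|_7+\|R\|_7\big).
$$

The proof of Theorem 1.1 rests on the following estimates.

**Proposition 3.1.** *On $[0,T]$ we have $|\zeta|^2=1+O(t)$ and*

$$
\mathcal E\lesssim\Big(\varepsilon+t^{12}+\int_0^t|S|\Big)^{11/12},\qquad\|\theta^\sharp\|_4\lesssim\varepsilon+t\mathcal E. \tag{3.2}
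$$

*There are functions $\tilde\chi=\chi+O(\varepsilon\mathcal E)$, $\tilde\eta=\eta+O(\varepsilon)$ and $\tilde S=S+O(\varepsilon)$ such that*

$$
\begin{aligned}
\dot{\tilde\chi}&=\tilde\eta+O\big((t+\mathcal E)\mathcal E+\varepsilon|\tilde S|\big),\\
\dot{\tilde\eta}&=-g\tilde S+O(\mathcal E+t|\tilde S|),\\
\dot{\tilde S}&=-i\varepsilon^{-1}\tilde\chi D+O(\mathcal E+|\tilde S|),\\
\dot D&=4\varepsilon^{-1}\operatorname{Im}(\bar{\tilde\chi}\tilde S)+O(1),
\end{aligned}\tag{3.3}
$$

*and*

$$
\tilde\chi(0)=O(\varepsilon^2),\qquad\tilde\eta(0)=\frac{ig\varepsilon}{4\omega_0},\qquad\tilde S(0)=O(\varepsilon),\qquad D(0)=1. \tag{3.4}
$$

We first deduce the theorem from the proposition.

*Proof of Theorem 1.1.* Set

$$
h=(\varepsilon/g)^{1/3},\qquad\tau_\varepsilon=\frac4{\sqrt3}\log\frac1h,\qquad\alpha_\varepsilon=\frac{\tau_\varepsilon}2=\frac2{3\sqrt3}\log\frac g\varepsilon .
$$

*Step 1: the exponential stage.* Let $\tau=t/h-\tau_\varepsilon$, so that $b(\tau)=h^2$ at $t=0$. Put

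$$
\mathbf V=(X,Y,\tilde S)=\Big(\frac{\tilde\chi}{gh^2},\frac{\tilde\eta}{gh},\tilde S\Big).
$$

Fix $K$ and $L$, and suppose that $|\tilde S|\le Kb$ up to some time $\tau\le L$. For small $\varepsilon$ we have $t\le h^{3/4}$, and (3.2) gives

$$
\mathcal E\lesssim\varepsilon^{-1/12}\Big(\varepsilon+\int_0^t|\tilde S|\Big)\lesssim h^{3/4}b .
$$

Hence (3.3) becomes

$$
\mathbf V'=\mathsf A\mathbf V-i\big(0,0,X(D-1)\big)+O(h^{1/2}b),\qquad D'=4\operatorname{Im}(\bar X\tilde S)+O(h), \tag{3.5}
$$

with constants depending on $K$ and $L$.

In the eigenbasis of $\mathsf A$, the coefficient of $(0,1,0)$ on $\mathbf v$ is $1/(3\nu)$. By (3.4),

$$
e^{(\tau+\tau_\varepsilon)\mathsf A}\mathbf V|_{t=0}=c_0e^{i\alpha_\varepsilon}e^{\nu\tau}\mathbf v+O(h^2+hb),\qquad c_0=\frac{ig}{12\omega_0\nu}\ne0 .
$$

This is bounded by $K_0b$ for some constant $K_0$. As long as $|\mathbf V|\le2K_0b$ and $\tau\le0$, we have $|D-1|\lesssim b^2+h\tau_\varepsilon$. Duhamel's formula then yields

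$$
\big|\mathbf V-e^{(\tau+\tau_\varepsilon)\mathsf A}\mathbf V|_{t=0}\big|\lesssim(h^{1/2}\tau_\varepsilon+b^2)\,b .
$$

By continuity, these bounds hold for $\tau\le-L_0$, where $L_0$ is a large constant.

On $[-L_0,L]$, the functions $\tilde S$ and $D$ are bounded and $b$ is bounded below. So (3.5) remains valid, and $\mathbf V$ stays bounded. Every limit point of $(e^{-i\alpha_\varepsilon}\mathbf V,D)$ therefore solves (2.5) and (2.6) with $c=c_0$. By Lemma 2.4, the whole family converges to that solution, locally uniformly in $\tau$.

*Step 2: the polynomial stage.* Let $\sigma=t-h\tau_\varepsilon\ge h$. Step 1 gives $\int_0^t|S|\lesssim\sigma$, so $\mathcal E+t\lesssim\sigma^{11/12}$ by (3.2). The four remainders in (3.3) are therefore

$$
O(\sigma^{11/6}),\qquad O(\sigma^{11/12}),\qquad O(1),\qquad O(1).
$$

Integrating from $\sigma=h$ gives $|\tilde\eta|\lesssim\sigma$ and $|\tilde\chi|\lesssim\sigma^2$. The leading terms cancel in

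$$
\frac d{dt}\Big(\operatorname{Im}(\bar{\tilde\chi}\tilde\eta)+\frac{g\varepsilon}4D\Big)=O(\sigma^{17/6}).
$$

Consequently

$$
|\operatorname{Im}(\bar{\tilde\chi}\tilde\eta)|\lesssim h^3+\sigma^{23/6}. \tag{3.6}
$$

Let $n=\tilde\chi/|\tilde\chi|$ and

$$
\Lambda=|n-e^{i\alpha_\varepsilon}n_*|+|\operatorname{Re}(\bar n\tilde S)+\ell|+\Big|\frac{\operatorname{Re}(\bar n\tilde\eta)}{g\sigma}-\ell\Big|+\Big|\frac{2|\tilde\chi|}{g\sigma^2}-\ell\Big| .
$$

Fix a small $\varrho>0$. By Step 1 and Lemma 2.4, there is $L\ge1/\varrho$ such that $\Lambda\le\varrho$ at $\sigma=Lh$, for all small $\varepsilon$. From that time on, as long as $|\tilde\chi|\ge g\ell\sigma^2/4$, (3.3) and (3.6) give

$$
\begin{aligned}
|\dot n|&\lesssim h^3\sigma^{-4}+\sigma^{-1/6},\\
\tfrac d{dt}\operatorname{Re}(\bar n\tilde S)&=O(|\dot n|+1),\\
\tfrac d{dt}\operatorname{Re}(\bar n\tilde\eta)&=-g\operatorname{Re}(\bar n\tilde S)+O(\sigma|\dot n|+\sigma^{11/12}),\\
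\tfrac d{dt}|\tilde\chi|&=\operatorname{Re}(\bar n\tilde\eta)+O(\sigma^{11/6}).
\end{aligned}
$$

The singular term drops out of the second line because $\bar n\tilde\chi D$ is real. Integrating the four lines in order, we find

$$
\Lambda\le C(\varrho+\sigma^{5/6}),
$$

with $C$ independent of $\varrho$ and $L$. For small $\varrho$ and $T$ this improves the assumed lower bound on $|\tilde\chi|$, so it holds up to $t=T$. Letting $\varepsilon\to0$ and then $\varrho\to0$, we obtain

$$
\limsup_{\varepsilon\to0}\Lambda(t)\le Ct^{5/6},\qquad0<t\le T. \tag{3.7}
$$

*Step 3: conclusion.* By Lemma 2.2 and $\theta=\Theta+O(t)$,

$$
\chi(\theta)=\chi(\theta)-\chi(\langle\theta\rangle)=\frac1{2\omega_0}\int\theta G+O(t\|\theta^\sharp\|_4).
$$

By (3.2), the remainder is $O(t^{35/12})+o(1)$. Thus (3.7) gives (1.4), with $|c_*|=\omega_0g\ell$.

Decrease $T$ so that $CT^{5/6}<|c_*|$. Along the two sequences on which $\varepsilon^{-2i/(3\sqrt3)}=\pm1$, the limit points of $\int\theta(t)G$ lie in disjoint discs. So $\theta(t)$ has no limit. Since $\rho=1/\theta+O(\varepsilon)$ is precompact in $C^0$, neither has $\rho(t)$.

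Finally, (3.6) and (3.7) give $\eta=g\ell t\,e^{i\alpha_\varepsilon}n_*+O(t^{11/6})+o(1)$. The same argument then applies to $\mathbb P\mathcal M(t)$. ∎

It remains to prove Proposition 3.1. Section 3.1 gives a general expansion. Sections 3.2–3.4 apply it to the acoustic variables, the momentum and the temperature.

### 3.1. Basic estimates

Call a map $F(\theta,U)$ *admissible* if it is a polynomial of degree at most two in $U$ and is of one of two kinds:

- it is smooth from $H^{m+3}$ to $H^m$ for $m\ge4$, and commutes with every $\mathcal T_c$;
- it is a smooth scalar functional on $H^7$ with a weight.

The maps $\mathcal F$ and $\mathcal B$ are admissible.

By Lemma 2.2, $\zeta_1,\bar\zeta_2$ have weight $1$, and $\bar\zeta_1,\zeta_2$ have weight $-1$. The *frequency* $k$ of a monomial $\mathfrak m$ in $\zeta,\bar\zeta$ is its degree in $\zeta$ minus its degree in $\bar\zeta$. We use three facts about monomials of degree at most two:

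- those of weight $\pm1$ are linear;
- those of weight $-2$ are $\bar\zeta_1^2$, $S$ and $\zeta_2^2$;
- those of frequency zero and nonzero weight are $S$ and $\bar S$.

**Lemma 3.2.** *If $F$ is admissible, then along the solution*

$$
F(\theta,U)=\sum_{\mathfrak m}\mathfrak m\,F_{\mathfrak m}(t)+O(\mathcal E)\quad\text{in }H^4\text{ or }\mathbb C. \tag{3.8}
$$

*The degree of $\mathfrak m$ is at most that of $F$, and $F_{\mathfrak m}$, $\dot F_{\mathfrak m}$ are bounded in $H^7$ or $\mathbb C$. If $F$ is field-valued and $\mathfrak m$ has weight $j$, then $F_{\mathfrak m}=(F_{\mathfrak m})_{[j]}$. If $F$ is scalar, only monomials with the weight of $F$ occur. If $\mathfrak m$ has frequency $k\neq0$, then*

$$
\mathfrak mF_{\mathfrak m}=\frac d{dt}\Big(\frac{i\varepsilon\,\mathfrak mF_{\mathfrak m}}{k\,\omega(\langle\theta\rangle)}\Big)+O(\mathcal E). \tag{3.9}
$$

*Proof.* We have

$$
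\mathcal M=\frac v\theta+\nabla(\psi+\kappa\log\theta)+\gamma\varepsilon\frac{qu}\theta. \tag{3.10}
$$

Hence $v=\mathbb P_\theta(\theta\,\mathbb P\mathcal M)+O(\varepsilon)$, and so $\|v^\sharp\|_7\lesssim\mathcal E$. It follows that $(\theta,U)$ is within $O(\mathcal E)$ in $H^7$ of $(\langle\theta\rangle,U^0)$, where

$$
U^0=(q_m,\langle v\rangle)+U_c(\langle\theta\rangle,\zeta).
$$

Expanding $F(\langle\theta\rangle,U^0)$ in $\zeta,\bar\zeta$ gives (3.8).

The coefficients are smooth functions of $(\langle\theta\rangle,q_m,\langle v\rangle)$. These quantities have bounded time derivatives, because the projection onto $(q_m,v)$ annihilates $L_\theta U$. They are also invariant under $\mathcal T_c$, which gives the statements about weights.

On the range of $U_c$, the operator $L_\theta$ acts by $Z\mapsto i\Omega Z$. By (3.1) and the chain rule,

$$
\begin{aligned}
\dot\zeta_1&=-i\varepsilon^{-1}(\omega\zeta_1+\bar\chi\zeta_2)+F_1+O(\varepsilon),\\
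\dot\zeta_2&=-i\varepsilon^{-1}(\chi\zeta_1+\omega\zeta_2)+F_2+O(\varepsilon),
\end{aligned}\tag{3.11}
$$

where $F_1,F_2$ are admissible, of weights $1$ and $-1$. Both $\chi(\theta)$ and $\omega(\theta)-\omega(\langle\theta\rangle)$ are $O(\mathcal E)$. Thus, for every frequency $k$,

$$
\varepsilon\dot{\mathfrak m}=-ik\,\omega(\langle\theta\rangle)\,\mathfrak m+O(\mathcal E), \tag{3.12}
$$

and (3.9) follows. ∎

### 3.2. Estimates for the potential part

The singular part of (3.11) preserves $|\zeta|^2$, so $|\zeta|^2=1+O(t)$. By Lemma 3.2, up to $O(\mathcal E)$, $F_1$ is a combination of $\zeta_1,\bar\zeta_2$, and $F_2$ is a combination of $\bar\zeta_1,\zeta_2$. Therefore

$$
\begin{aligned}
\dot S&=-i\varepsilon^{-1}\chi D+c_1S+c_2\bar\zeta_1^2+c_3\zeta_2^2+O(\mathcal E),\\
\dot D&=4\varepsilon^{-1}\operatorname{Im}(\bar\chi S)+O(1),
\end{aligned}
$$

with $c_j,\dot c_j=O(1)$. We define $\tilde S$ by removing the two oscillating terms with (3.9). This proves the last two equations of (3.3), for any $\tilde\chi=\chi+O(\varepsilon\mathcal E)$.

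The other modes satisfy

$$
\partial_tR+\varepsilon^{-1}L_\theta R=\mathcal G(\theta,U)+O(\varepsilon),\qquad\mathcal G=\mathbb Q_\theta\mathcal B+\mathbb Q'_\theta[\mathcal F]U, \tag{3.13}
$$

and $\mathcal G$ is admissible. We have $\mathbb Q'=\mathbb Q'\mathbb Q+\mathbb Q\mathbb Q'$ and $\mathbb Q_{\langle\theta\rangle}U^0=0$. So every coefficient $\mathcal G_{\mathfrak m}$ lies in the range of $\mathbb Q_{\langle\theta\rangle}$. Since $|k|\le2$, (2.3) allows us to solve

$$
\big(L_{\langle\theta\rangle}-ik\,\omega(\langle\theta\rangle)\big)H_{\mathfrak m}=\mathcal G_{\mathfrak m}
$$

in that range. The solution is expressed through the reduced resolvent of $A_{\langle\theta\rangle}$, so $H_{\mathfrak m}$ and $\dot H_{\mathfrak m}$ are bounded in $H^1$.

By (3.12), the function $\tilde R=R-\varepsilon\sum\mathfrak mH_{\mathfrak m}$ satisfies $\partial_t\tilde R+\varepsilon^{-1}L_\theta\tilde R=O(\mathcal E)$ in $L^2$. The energy estimate for $(\cdot,\cdot)_\theta$ gives

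$$
\|R\|\lesssim\varepsilon+t\mathcal E. \tag{3.14}
$$

### 3.3. Estimates for the incompressible part

Up to $O(\varepsilon)$, the right side of (1.7) is admissible. Taking its $\sharp$-part removes the monomials of weight zero. All the remaining ones, except $S$ and $\bar S$, are covered by (3.9). Since $\mathbb P\mathcal M^\sharp(0)=O(\varepsilon)$ by (3.10), integration in time gives

$$
\|\mathbb P\mathcal M^\sharp\|\lesssim\varepsilon+t\mathcal E+\int_0^t|S|. \tag{3.15}
$$

Next, testing (1.7) with $\Xi$ yields

$$
\dot\eta=-\frac1{2\omega_0}\int\big(\theta^{-1}u\otimes u-\mathbb S(u)\big):\nabla\Xi+O(\varepsilon).
$$

The integral is admissible of weight $-2$, so only its quadratic part contributes to (3.8). Let $\psi_c=a\omega^{-1}\operatorname{Im}(\zeta_1\Phi+\zeta_2\bar\Phi)$, with $\omega$ and $\Phi$ evaluated at $\langle\theta\rangle$. By (2.1),

$$
\dot\eta=-\frac1{4\omega_0}\int|\nabla\psi_c|^2\,\nabla\langle\theta\rangle\cdot\Xi+O(\mathcal E).
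$$

The relevant Fourier component is

$$
(|\nabla\psi_c|^2)_{[-2]}=-\frac{a^2}{4\omega^2}(\bar\zeta_1-\zeta_2)^2\,\nabla\bar\Phi\cdot\nabla\bar\Phi .
$$

Using (2.2), we obtain

$$
\dot\eta=\tfrac12g_1(t)(\bar\zeta_1-\zeta_2)^2+O(\mathcal E),\qquad g_1(0)=g,\qquad\dot g_1=O(1).
$$

By (3.9), the second equation of (3.3) holds for

$$
\tilde\eta=\eta+\frac{i\varepsilon g_1}{4\omega(\langle\theta\rangle)}(\bar\zeta_1^2-\zeta_2^2). \tag{3.16}
$$

It remains to find the initial value. By (1.3) and (3.10), $\mathcal M(0)_{[-2]}$ is a constant multiple of $\bar\Phi_0\nabla\bar\Phi_0$, which is a gradient. Hence $\eta(0)=0$ exactly, and $\tilde\eta(0)=ig\varepsilon/(4\omega_0)$.

### 3.4. Estimates for the temperature

The map $\mathcal F$ is affine in $U$. Its expansion contains no monomial of weight $\pm2$, and those of weight $\pm1$ have nonzero frequency. Therefore

$$
\|\theta^\sharp\|_4\lesssim\varepsilon+t\mathcal E,\qquad\|\theta_{[-2]}\|_4\lesssim t\mathcal E. \tag{3.17}
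$$

Combining (3.14), (3.15) and (3.17) with $\|f\|_7\lesssim\|f\|^{11/12}\|f\|_{84}^{1/12}$, we get

$$
\mathcal E^{12/11}\lesssim\varepsilon+t\mathcal E+\int_0^t|S| .
$$

Young's inequality now gives (3.2).

The equation for $\chi$ requires one more order of accuracy. By (3.1),

$$
A_\theta\psi=-\operatorname{div}w=\varepsilon(\partial_tq-\mathcal B_q)+O(\varepsilon^2).
$$

Put $N(\theta,q)=\chi'_\theta[\mathcal K_\theta(\theta\nabla A_\theta^{-1}q)]$. Since $\mathcal F(\theta,w)=\mathcal F(\theta,v)+\mathcal K_\theta(\theta\nabla\psi)$, we find

$$
\frac d{dt}(\chi-\varepsilon N)=\chi'_\theta[\mathcal F(\theta,v)]+\varepsilon Q_1+O(\varepsilon^2),
$$

where

$$
Q_1=-\gamma^2\kappa\,\chi'_\theta[q\theta\Delta\theta]-N(\theta,\mathcal B_q)-\partial_\theta N(\theta,q)[\mathcal F].
$$

Both $N$ and $Q_1$ are admissible of weight $-2$. As $N$ is linear in $U$, Lemma 3.2 gives $N=O(\mathcal E)$.

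By (3.10), $\chi'_\theta[\mathcal F(\theta,v)]=\eta+J(\theta,v)+\varepsilon Q_2$, where

$$
J(\theta,v)=\chi'_\theta[\mathcal F(\theta,v)]+\frac1{2\omega_0}\int\frac{v\cdot\Xi}\theta,\qquad Q_2=\frac\gamma{2\omega_0}\int\frac{q\,u\cdot\Xi}\theta .
$$

The functional $J$ is smooth on $H^4$ and has weight $-2$. It therefore vanishes at $(\langle\theta\rangle,\langle v\rangle)$, and its differential there involves only the $[-2]$ components.

Moreover, $J$ is affine in $v$. By Lemma 2.2(2) and (2.2), $\partial_vJ$ vanishes on divergence-free fields when $\theta=\Theta$. Taylor's formula and (3.17) then give

$$
|J|\lesssim\|\theta_{[-2]}\|_4+t\|v^\sharp\|_4+\mathcal E^2\lesssim(t+\mathcal E)\mathcal E .
$$

Applying Lemma 3.2 to $Q_1+Q_2$ and using (3.16), we arrive at

$$
\frac d{dt}(\chi-\varepsilon N)=\tilde\eta+\varepsilon(c_4S+c_5\bar\zeta_1^2+c_6\zeta_2^2)+O\big((t+\mathcal E)\mathcal E\big),
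$$

with $c_j,\dot c_j=O(1)$. By (3.9), a correction of size $\varepsilon^2$ removes the two oscillating terms. This defines $\tilde\chi=\chi+O(\varepsilon\mathcal E)$ and proves the first equation of (3.3).

Since $\chi(\Theta)=0$ and $\mathcal E(0)=O(\varepsilon)$, we have $\tilde\chi(0)=O(\varepsilon^2)$. This completes the proof of Proposition 3.1. ∎

## 4. Incompressible limit after translation

In this section all solutions are translated by $c_\varepsilon=|\log\varepsilon|/(3\sqrt3)$. This multiplies $\chi$ and $S$ by $\varepsilon^{2i/(3\sqrt3)}$.

The time derivatives of $(\theta,q_m,v)$ are bounded. Hence every sequence $\varepsilon\to0$ has a subsequence along which these quantities converge in $C([0,T];H^{80})$. By (3.7), every limit satisfies

$$
|\chi|=\tfrac12g\ell t^2\big(1+O(t^{5/6})\big),\qquad n:=\frac\chi{|\chi|}=n_0+O(t^{5/6}), \tag{4.1}
$$

with the same $n_0$ and the same constants.

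For $t>0$ the two frequencies $\omega_\pm=\omega\pm|\chi|$ are thus distinct. Their eigenfunctions are given by $\phi_++i\phi_-=\sqrt2\,\bar n^{1/2}\Phi$. With $\xi_\pm=\theta\nabla\phi_\pm$, define

$$
\begin{aligned}
\Gamma_\pm={}&\frac1{\omega_\pm^2}\int\nabla\phi_\pm\cdot\Big(\theta\operatorname{div}\mathbb S(\xi_\pm)-u\cdot\nabla\xi_\pm-\xi_\pm\cdot\nabla u-\kappa\nabla\mathcal K_\theta\xi_\pm\Big)\\
&-\frac1{2\omega_\pm^2}\int\mathcal F(\theta,v)|\nabla\phi_\pm|^2-\Big(\gamma-\frac12\Big)\int\phi_\pm^2\operatorname{div}u ,
\end{aligned}\tag{4.2}
$$

where $u=v+\kappa\nabla\theta$. We first identify the equations satisfied by a limit.

**Proposition 4.1.** *Along such a subsequence, $R(t)\to0$ in $L^2$ for every $t$, and the velocity converges weakly to $v+\kappa\nabla\theta$. The limit satisfies (1.5) and (1.6).*

*Proof.* On compact subsets of $(0,T]$, the eigenpairs are also defined for small $\varepsilon>0$. Put

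$$
z_\pm=\int Z\phi_\pm=\int q\phi_\pm+\frac i{\omega_\pm}\int w\cdot\nabla\phi_\pm .
$$

Dropping the index, (3.1) gives

$$
\begin{aligned}
\dot z+\frac{i\omega}\varepsilon z={}&\int\mathcal B_q\phi+\frac i\omega\int\mathcal B_w\cdot\nabla\phi-i\frac{\dot\omega}\omega\operatorname{Im}z\\
&+\Big[\int q\dot\phi+\frac i\omega\int w\cdot\nabla\dot\phi\Big]+O(\varepsilon).
\end{aligned}\tag{4.3}
$$

A monomial $\mathfrak m$ in $z_\pm,\bar z_\pm$ therefore satisfies $\varepsilon\dot{\mathfrak m}+i\varpi\mathfrak m\to0$, where $\varpi$ is the corresponding signed sum of the limit frequencies. It follows that $\mathfrak m\rightharpoonup0$ if $\varpi$ does not vanish. This covers all monomials of degree one, two or three, except $|z_\pm|^2$.

Similarly, any weak limit of $\mathfrak mR$ lies in $\operatorname{Ran}\mathbb Q_\theta$ and is annihilated by $L_\theta+i\varpi$. By (2.3),

$$
\mathfrak mR\rightharpoonup0\qquad\text{if }\deg\mathfrak m\le2. \tag{4.4}
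$$

*Step 1: the other modes vanish.* Write $R=(R_q,R_w)$ with $R_w=\theta\nabla\psi_R$. By (3.13),

$$
\frac12\frac d{dt}(R,R)_\theta=\sum_{j=1}^3I_j+O(\|R\|^2+\varepsilon),
$$

where

$$
\begin{aligned}
I_1&=(\mathcal G(\theta,U-R),R)_\theta,\\
I_2&=\big(\mathbb Q'_\theta[\mathcal F]R+\mathbb Q'_\theta[\mathcal K_\theta R_w](U-R),\,R\big)_\theta,\\
I_3&=(\mathcal B(\theta,U)-\mathcal B(\theta,U-R),R)_\theta .
\end{aligned}
$$

The term $I_1$ is bounded, and $\int_0^tI_1\to0$ by (4.4).

For $I_2$, the operator $\mathbb Q'_\theta[\mathcal F]$ is bounded on $L^2$. Differentiating $\mathbb Q_\theta((q_m,v)+U_c(\theta,\zeta))=0$ in $\theta$ gives

$$
\mathbb Q'_\theta[\vartheta](U-R)=-\mathbb Q_\theta\,\partial_\theta U_c[\vartheta].
$$

We have $\|\mathbb Q_\theta(q,w)\|\lesssim\|q\|+\|\operatorname{div}w\|$. For $U_c$, the functions $q$ and $\operatorname{div}w$ are $\operatorname{Re}Z$ and $-\Omega\operatorname{Im}Z$. By Lemma 2.2(3), the last display is thus $O(\|\vartheta\|_{-1})$ in $L^2$. Since $\|\mathcal K_\theta R_w\|_{-1}\lesssim\|R\|$, we get $|I_2|\lesssim\|R\|^2$.

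In $I_3$, the transport terms and the terms with no derivative on $R$ are $O(\|R\|^2)$. After integration by parts, what remains is

$$
\int R_w\cdot\operatorname{div}\mathbb S(R_w)+\kappa\int\mathcal K_\theta R_w\,\Delta\psi_R+2\gamma\int q\,R_w\cdot\nabla R_q .
$$

The first integral is nonpositive. The second is at most $C\|R\|^2$ by Young's inequality, because

$$
\mathcal K_\theta R_w=-(\gamma-1)\theta^2\Delta\psi_R-\gamma R_w\cdot\nabla\theta .
$$

In the third we substitute $\theta\nabla R_q=-\varepsilon\partial_tR_w+O(\varepsilon)$ and integrate by parts in time. Since $\varepsilon\partial_t(q/\theta)=O(1)$, its time integral is $O(\varepsilon+\int_0^t\|R\|^2)$.

Altogether $\|R(t)\|^2\le o(1)+C\int_0^t\|R\|^2$. Gronwall's lemma gives $R\to0$.

*Step 2: the limit equations.* By (4.3), we may assume that $\frac12|z_\pm|^2\to E_\pm$ locally uniformly on $(0,T]$. Then

$$
(\operatorname{Re}z_\pm)^2\rightharpoonup E_\pm,\qquad(\operatorname{Im}z_\pm)^2\rightharpoonup E_\pm,\qquad\operatorname{Re}z_\pm\operatorname{Im}z_\pm\rightharpoonup0 .
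$$

Since $w\rightharpoonup v$ and $\mathcal F$ is affine, the limit satisfies $\partial_t\theta=\mathcal F(\theta,v)$. This is the first line of (1.5).

The weak limit of $\rho u\otimes u$ contains the additional term $\sum_\pm E_\pm\omega_\pm^{-2}\theta\nabla\phi_\pm\otimes\nabla\phi_\pm$. So (1.7) and (2.1) give the second line of (1.5).

Next, multiply (4.3) by $\bar z$ and take the real part. The function $\dot\phi$ has mean zero and is orthogonal to $\phi$. Up to $o(1)$, every term of the bracket therefore contains an amplitude of the other mode, and it contributes nothing in the limit.

In the remaining terms only the multiples of $(\operatorname{Re}z)^2$ and $(\operatorname{Im}z)^2$ survive. Using $2\omega\dot\omega=\int\partial_t\theta\,|\nabla\phi|^2$, their coefficients add up to (4.2). Hence $\dot E_\pm=\Gamma_\pm E_\pm$.

Finally,

$$
\tfrac12|z_\pm|^2=\tfrac14a^2\big(|\zeta|^2\pm2\operatorname{Re}(\bar nS)\big).
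$$

Together with (3.7) and $|\zeta|^2=1+O(t)$, this gives the values $E_\pm(0)$ in (1.6). ∎

*Proof of Theorem 1.3.* We show that any two limits coincide on a fixed short interval. Let $\delta$ denote their difference. By (4.1),

$$
M:=\sup_{0<t\le T}t^{-5/6}|\delta n(t)|<\infty .
$$

We begin with energy estimates. The equation $\partial_t\theta=\mathcal F(\theta,v)$ is a transport equation if $\kappa=0$, and is uniformly parabolic if $\kappa>0$. Hence

$$
\|\delta\theta\|\lesssim\int_0^t\|\delta v\|,\qquad\kappa\int_0^t\|\delta\theta\|_2^2\lesssim\int_0^t\|\delta v\|^2. \tag{4.5}
$$

The quantities $W$ and $\Gamma_\pm$ are quadratic in $\phi_\pm$, so they are affine in $n,\bar n$. For instance,

$$
|\nabla\phi_\pm|^2=|\nabla\Phi|^2\pm\operatorname{Re}(\bar n\,\nabla\Phi\cdot\nabla\Phi). \tag{4.6}
$$

We use Lemma 2.2(3), and in (4.2) we integrate by parts to move all derivatives off the differences. This gives

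$$
\|\delta W\|+|\delta\Gamma_\pm|\lesssim\|\delta\theta\|+\|\delta v\|+|\delta E|+|\delta n|,\qquad E=(E_+,E_-).
$$

With a modified pressure, the momentum equation reads

$$
\rho(\partial_tv+u\cdot\nabla v)+\nabla\Pi=\mu\Delta v-\kappa\,(u\cdot\nabla+\kappa\Delta\theta)\nabla\log\theta+\tfrac12W\nabla\theta .
$$

We test the difference of the two equations with $\delta v$, and use $\int W\nabla\delta\theta\cdot\delta v=-\int\delta\theta\,\nabla W\cdot\delta v$. Together with the equations for $E_\pm$, this gives

$$
\|\delta v\|+|\delta E|\lesssim\int_0^t\big(\|\delta v\|+|\delta E|+\|\delta\theta\|+\kappa\|\delta\theta\|_2+|\delta n|\big).
$$

By (4.5), for small $T$,

$$
\|\delta v\|+|\delta E|\lesssim Mt^{11/6},\qquad\|\delta\theta\|\lesssim Mt^{17/6}. \tag{4.7}
$$

To close the estimate we need the leading constant in $\delta\chi$. In the limit, $\eta=-(2\omega_0)^{-1}\int\rho v\cdot\Xi$. Test the momentum equation in (1.5) with $\Xi$, and use (4.6), (2.2) and $E_+-E_-=-a^2\ell+O(t)$. We obtain

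$$
\frac d{dt}\delta\eta=g\ell\,\delta n+O\big(t|\delta n|+|\delta E|+\|\delta v\|+\|\delta\theta\|\big).
$$

Testing the temperature equation with $G$ gives

$$
\frac d{dt}\chi'_\Theta[\delta\theta]=\delta\eta+O(\|\delta\theta\|+t\|\delta v\|).
$$

By Lemma 2.2(3), $\delta\chi=\chi'_\Theta[\delta\theta]+O(t\|\delta\theta\|)$. Integrating twice and using (4.7), we find

$$
|\delta\chi|\le\frac{36}{187}\,g\ell\,Mt^{17/6}(1+Ct).
$$

The difference $|\delta n|$ is at most $|\delta\chi|$ divided by the smaller of the two values of $|\chi|$. So (4.1) yields

$$
M\le\frac{72}{187}\,(1+CT^{5/6})\,M .
$$

For small $T$ this forces $M=0$, and the two limits coincide by (4.7). The whole translated family therefore converges.

By (4.1), $\chi(\theta_*(t))\ne0$ for $t>0$, so $\theta_*(t)$ depends on $x_1$. As $\varepsilon\to0$, the shift $c_\varepsilon$ takes every value modulo $2\pi$ infinitely often. The limit points of the original family are thus exactly the translates of $(\theta_*,u_*)$.

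Finally, the energy estimates above with $W=0$ show that solutions of (1.2) with this regularity are unique. Those with data (1.6) are therefore independent of $x_1$, and no translate of $(\theta_*,u_*)$ solves (1.2). ∎
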